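\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\DL}{\textnormal{DL}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Lattices in compactly generated solvable groups]{Lattices in compactly generated solvable groups are uniform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40 (primary); 22D05, 20F16, 20E22 (secondary)}

\begin{abstract}
We prove that every closed subgroup of finite covolume in a compactly generated solvable locally compact group is cocompact. This extends Mostow's theorem on solvable Lie groups and a theorem of Bader, Caprace, Gelander and Mozes on nilpotent-by-nilpotent groups. We also show that ``solvable'' cannot be weakened to ``amenable'': there is a compactly generated amenable group with a finitely generated non-uniform lattice.
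\end{abstract}

\maketitle

\section{Introduction}

A closed subgroup $H$ of a locally compact group $G$ has \emph{finite covolume} if $G/H$ carries a $G$-invariant Radon probability measure. A \emph{lattice} is a discrete subgroup of finite covolume, and it is \emph{uniform} if it is cocompact. Mostow \cite{Mostow} proved that in a connected solvable Lie group, finite covolume implies cocompactness. Benoist and Quint \cite{BQ} obtained the $p$-adic analogue. Bader, Caprace, Gelander and Mozes \cite{BCGM} called this implication \emph{property (M)} and established it for amenable linear locally compact groups. They found that it fails for some metabelian groups, which are not compactly generated, and they proved that it holds for compactly generated nilpotent-by-nilpotent groups.

This leaves two problems, which to our knowledge have remained open. Does Mostow's theorem hold for all compactly generated solvable groups? Does it hold for all compactly generated amenable groups? We settle both, and the answers are different.

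\begin{theorem}\label{main}~
\begin{enumerate}[(a)]
\item\label{ma} Let $G$ be a compactly generated locally compact group. Suppose that $G$ is solvable or, more generally, has an open solvable normal subgroup. Then every closed subgroup of finite covolume in $G$ is cocompact.
\item\label{mb} There is a compactly generated, totally disconnected, locally compact group $G=N\rtimes(K\rtimes\Z)$, with $N$ discrete and locally finite and $K$ profinite, that contains a finitely generated non-uniform lattice $\Gamma$. The group $G$ is amenable, and $\Gamma$ is (locally finite)-by-cyclic.
\end{enumerate}
\end{theorem}

It follows from (\ref{ma}) that every lattice in a compactly generated solvable group is finitely generated.

Our starting point is the work of Cornulier, Fisher and Kashyap \cite{CFK} on cross-wired lamplighters, the uniform lattices in isometry groups of Diestel--Leader graphs. They encode such a lattice by increasing chains of subgroups and a finite space of double cosets, and they obtain transitive actions by climbing a chain until the double cosets merge into one. We carry out the same climb when the space of double cosets is only known to have finite mass.

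Let $O_0\le O_1\le\cdots$ be open subgroups of $G$, and let $x$ be a point of the probability space $(G/H,\mu)$. The ratios $\mu(O_nx)/\mu(O_{n+1}x)$ tend to $1$. If there is a gap below $1$ that these ratios cannot enter, then the orbits $O_nx$ are eventually constant. The following examples show the two possible behaviours.

\begin{example}[Diestel--Leader graphs]
In $\Isom(\DL(n,n))$ there is a natural chain with all indices equal to $n^2$. The ratios are then multiples of $1/n^2$, so there is a gap. Hence all lattices are uniform (Corollary \ref{dl}), and the description in \cite{CFK} covers all of them.
\end{example}

\begin{example}[after \cite{BCGM}]\label{bcgm}
Take prime powers $q_i$ with $\sum 1/q_i<\infty$, and let $G=(\bigoplus_i\F_{q_i})\rtimes\prod_i\F_{q_i}^*$. Let $\Gamma$ be the direct sum of the stabilizers of the points $1\in\F_{q_i}$ in the affine groups $\F_{q_i}\rtimes\F_{q_i}^*$. Adding the fields one at a time gives a chain with ratios $1-1/q_i$. There is no gap, and $\Gamma$ is a non-uniform lattice.
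\end{example}

In a compactly generated solvable group the indices in the chain need not be bounded. We use compact generation to restrict the primes that occur in them to a finite set. The gap then comes from a statement about finite solvable groups, Proposition \ref{gap}. The group in (\ref{mb}) is a relative of the cross-wired lamplighters in which more and more lamps are wired to common switches as one travels out a cusp.

We do not know the answers to the following.

\begin{question}~
\begin{enumerate}
\item Can a finitely generated solvable group be a non-uniform lattice in a locally compact group that is not solvable?
\item Can a compactly presented amenable group contain a non-uniform lattice?
\end{enumerate}
\end{question}

Section \ref{orbits} contains the proof of Theorem \ref{main}(\ref{ma}). Section \ref{ex} constructs the example in Theorem \ref{main}(\ref{mb}) and comments on it.

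\section{Orbits of open subgroups}\label{orbits}

\subsection{Preliminary remarks}

Throughout this section $H$ is a closed subgroup of finite covolume in $G$, and $\mu$ is the invariant probability measure on $X=G/H$. Non-empty open subsets of $X$ have positive measure. If $O$ is an open subgroup of $G$, then every orbit $Ox$ is open in $X$ and is homeomorphic to $O/O_x$, where $O_x$ is the stabilizer of $x$. In particular $O_x$ has finite covolume in $O$.

We use three standard results.
\begin{itemize}
\item If $H\le L\le G$ with $L$ closed, then $H$ has finite covolume in $L$, and $L$ has finite covolume in $G$ \cite[Lemma 1.6]{Rag}.
\item A closed cocompact subgroup of a compactly generated locally compact group is compactly generated \cite[Section 2.C]{CH}.
\item A closed subgroup of finite covolume in a connected solvable Lie group is cocompact (\cite{Mostow}, \cite[Theorem 3.1]{Rag}).
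\end{itemize}

The \emph{density} of a subset $Y$ of a finite set $V$ is $|Y|/|V|$.

\begin{lemma}\label{ratio}
Let $O'\le O$ be open subgroups of $G$ with $[O:O']$ finite, and let $x\in X$. Then $\mu(O'x)/\mu(Ox)$ is the density in $O/O'$ of the $O_x$-orbit of the base point.
\end{lemma}

\begin{proof}
Let $O''$ be the normal core of $O'$ in $O$. The equivariant map $Ox\to O/O''O_x$ sends the normalized measure on $Ox$ to the uniform measure, and $O'x$ is the preimage of $O'O_x/O''O_x$. So the ratio is the density of $O'O_x/O''$ in the finite group $O/O''$. By inversion, this is the density of $O_xO'/O'$ in $O/O'$.
\end{proof}

\begin{lemma}\label{climb}
Let $O_0\le O_1\le\cdots$ be open subgroups of $G$ with union $O$, and let $x\in X$. Suppose that for some $\delta>0$, each ratio $\mu(O_nx)/\mu(O_{n+1}x)$ is either equal to $1$ or at most $1-\delta$. Then $O_nx=Ox$ for large $n$.
\end{lemma}

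\begin{proof}
The numbers $\mu(O_nx)$ increase to $\mu(Ox)>0$. So the ratios tend to $1$, and are eventually equal to $1$. For large $n$ the set $Ox\smallsetminus O_nx$ is therefore null. It is a union of $O_n$-orbits, so it is open, and hence empty.
\end{proof}

These two lemmas already deal with Diestel--Leader graphs.

\begin{cor}\label{dl}
For $m,n\ge2$, every closed subgroup of finite covolume in $\Isom(\DL(m,n))$ is cocompact.
\end{cor}

\begin{proof}
By \cite{BNW} (see also \cite[Section 2]{CFK}), this group has an open normal subgroup $U$ that is the product of two factors. Each factor consists of the automorphisms of one of the two defining trees that fix the distinguished end and preserve its horocycles. Since the quotient by $U$ is discrete, $U$ has finitely many orbits in $X$. Choose a vertex in each tree, and let $O_k\le U$ be the stabilizer of their $k$-th ancestors. Then $O_k$ is compact and open, $[O_{k+1}:O_k]=mn$, and $\bigcup_kO_k=U$. By Lemmas \ref{ratio} and \ref{climb}, with $\delta=1/(mn)$, each $U$-orbit is an orbit of some $O_k$, and so is compact.
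\end{proof}

Compact generation enters through the next two lemmas. The first supplies a gap for chains that come from normal subgroups.

\begin{lemma}\label{normal}
Suppose that $G$ is compactly generated and that $U$ is a compact open subgroup. Let $B_1\le B_2\le\cdots$ be normal subgroups of $G$ such that $\bigcup_r UB_r$ is transitive on $X$. Then some $UB_r$ is transitive on $X$.
\end{lemma}

\begin{proof}
Choose a finite symmetric set $\Sigma$ that generates $G$ together with $U$. Choose $d$ such that $U\cap gUg^{-1}$ has index at most $d$ in $gUg^{-1}$ for all $g\in\Sigma$. For large $r$, the open subgroup $O=UB_r$ has an orbit $Y$ with $\mu(Y)>d/(d+1)$.

Let $g\in\Sigma$. The subgroup $O'=(U\cap gUg^{-1})B_r$ is contained in $O$ and has index at most $d$ in $gOg^{-1}$. As $gY$ is an orbit of $gOg^{-1}$, it is covered by $d$ translates of any $O'$-orbit that it contains. So each such $O'$-orbit has measure at least $\mu(Y)/d>1-\mu(Y)$. It therefore meets $Y$, and so lies in $Y$. Thus $gY\subset Y$ for all $g\in\Sigma$, and $Y=X$.
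\end{proof}

Let $S$ be a finite set of primes. An \emph{$S$-number} is a positive integer whose prime factors all lie in $S$. An \emph{$S$-group} is a finite group whose order is an $S$-number, and a \emph{pro-$S$ group} is an inverse limit of $S$-groups. The following is well known; compare \cite{CRW}.

\begin{lemma}\label{primes}
Let $U$ be a compact open subgroup of a compactly generated group $G$, and let $W$ be the normal core of $U$. Then $G/W$ is second countable, and $U/W$ is pro-$S$ for some finite set of primes $S$.
\end{lemma}

\begin{proof}
The set $G/U$ is the vertex set of a connected $G$-invariant graph of some finite degree $d$ \cite[Section 2.E]{CH}. The kernel of the action is $W$, which gives second countability. The pointwise stabilizer of the ball of radius $r\ge0$ about the base vertex acts on the ball of radius $r+1$ through a subgroup of a power of $\Sym(d)$. So we can take for $S$ the set of primes at most $d$.
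\end{proof}

\subsection{A gap for finite solvable groups}

\begin{prop}\label{gap}
For each finite set of primes $S$ there is $\delta>0$ with the following property. If a solvable $S$-group $P$ acts by affine transformations on an abelian $S$-group $V$, then every orbit has density either equal to $1$ or at most $1-\delta$.
\end{prop}

Example \ref{bcgm} shows that $\delta$ must depend on $S$. We first treat primitive linear groups, using the classical description of their structure \cite{Sup}. Recall that an irreducible linear group is \emph{primitive} if it does not permute the summands of any direct sum decomposition into two or more non-zero subspaces.

\begin{lemma}\label{primitive}
There is a constant $c=c(S)\ge4$ such that the following holds. Let $p\in S$, let $W$ be a finite $\F_p$-vector space with $|W|>c$, and let $P\le\GL(W)$ be a primitive solvable $S$-group. Then $|P|\le|W|/2$.
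\end{lemma}

\begin{proof}
Put $n=\dim W$, and let $A$ be a maximal abelian normal subgroup of $P$. By Clifford's theorem and primitivity, $W$ is an isotypic $A$-module. So the subalgebra $\mathbf k=\F_p[A]$ of $\End(W)$ is a field, of order $p^a$ with $a\le n$, and $|A|$ is an $S$-number dividing $p^a-1$. For a prime $q\ne p$, the $q$-adic valuation $v_q$ satisfies
\[v_q(p^a-1)\le v_q(p^{2(q-1)a}-1)=v_q(p^{2(q-1)}-1)+v_q(a).\]
Hence $|A|\le c_1n$, where $c_1$ depends only on $S$.

Let $B/A$ be maximal among the abelian normal subgroups of $P/A$ contained in $C_P(A)/A$. The centre of $B$ is an abelian normal subgroup of $P$ containing $A$, so it equals $A$. The group $B$ acts $\mathbf k$-linearly on $\End_{\mathbf k}(W)$ by conjugation. Each $b\in B$ is an eigenvector for this action, with character $g\mapsto gbg^{-1}b^{-1}\in A\le\mathbf k^*$. Distinct cosets of $A$ give distinct characters, and hence linearly independent eigenvectors. Therefore $[B:A]\le n^2$ and $|B|\le c_1n^3$.

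Next, $C_P(B)=A$. Otherwise, by solvability, $C_P(B)/A$ contains a non-trivial abelian normal subgroup $D/A$ of $P/A$. Then $BD/A$ is abelian and normal, and is contained in $C_P(A)/A$. So $D\le B$ by maximality, and $D$ lies in the centre $A$ of $B$, a contradiction.

Since $B$ has a generating set with at most $\log_2|B|$ elements, we get
\[|P|\le|A|\,|\Aut(B)|\le|B|^{1+\log_2|B|},\qquad |B|\le c_1n^3.\]
This is at most $2^{n-1}\le|W|/2$ when $n$ is large in terms of $S$. As $p\in S$, the dimension $n$ is large whenever $|W|$ is.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Let $\delta=1/c$, with $c$ as in Lemma \ref{primitive}, and let $Y\ne V$ be an orbit. We argue by induction on $|V|$, and we may assume that $P$ acts faithfully.

Suppose that a subgroup $0\ne V'\ne V$ is invariant under the linear parts of the elements of $P$. If the image of $Y$ in $V/V'$ is a proper subset, we apply induction to $V/V'$. If not, $P$ is transitive on the cosets of $V'$. Then $Y$ meets each coset in an orbit of the stabilizer of that coset, with the same density as $Y$, and we apply induction to this orbit.

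So we may assume that the linear parts make $V$ an irreducible module over $\F_p$, for some $p\in S$. The translations in $P$ form a submodule and $P$ is not transitive, so $P$ contains no non-trivial translation. If $P$ is trivial, $Y$ has density at most $1/2$. Otherwise let $Q$ be a minimal normal subgroup of $P$. It is a $q$-group for some prime $q$. By irreducibility its linear parts fix no non-zero vector, so $q\ne p$. The barycentre of a $Q$-orbit is then the unique point fixed by $Q$, and it is fixed by $P$. Taking it as the origin, we may assume that $P$ is linear.

Write $V=W_1\oplus\cdots\oplus W_k$, where the summands are non-zero and permuted transitively by $P$, and $k\ge1$ is as large as possible. The stabilizer $P_1$ of $W_1$ acts primitively on $W_1$. We claim that $W_1$ has a $P_1$-invariant subset $Z_1$ of density $\theta\in[\delta,1-\delta]$. If $|W_1|\le c$, take $Z_1=\{0\}$. If $|W_1|>c$, then all $P_1$-orbits in $W_1$ have density at most $1/2$ by Lemma \ref{primitive}. Adding them one at a time, we find a union of orbits with density in $[1/4,3/4]$.

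Let $Z_i\subset W_i$ be the translate of $Z_1$ under $P$. For $v=(v_1,\dots,v_k)$, the number of indices $i$ with $v_i\in Z_i$ is constant on $Y$. So for $v\in Y$, the coordinates $v_2,\dots,v_k$ determine whether $v_1\in Z_1$. Hence $Y$ has density at most $\max(\theta,1-\theta)\le1-\delta$.
\end{proof}

\subsection{Proof of part (\ref{ma})}

The main step is the following.

\begin{prop}\label{abelian}
Let $G$ be compactly generated and totally disconnected, with an open solvable subgroup. Let $A$ be a closed abelian normal subgroup of $G$ such that $AH$ is dense. Then $X=G/H$ is compact.
\end{prop}

\begin{proof}
Choose a solvable compact open subgroup $U$. Dividing by a compact normal subgroup affects neither the hypotheses nor the conclusion. So by Lemma \ref{primes} we may assume that $G$ is second countable and that $U$ is pro-$S$, with $S$ finite. Let $x$ be the base point of $X$ and put $A_0=A\cap U$. Since $AH$ is dense, the group $VA$ is transitive on $X$ for every open subgroup $V$.

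Write $m_k\to_S0$ if $(m_k)$ is a sequence of integers and each $S$-number divides all but finitely many $m_k$. In that case $u^{m_k}\to1$ uniformly in $u\in U$.

The group $U$ acts continuously by conjugation on the countable discrete group $A/A_0$. For $a\in A$, let $U_a$ be the stabilizer of $aA_0$. It is an open subgroup of $U$ containing $A_0$. For $u\in U_a$ we have $u^{-1}au=ac$ with $c\in A_0$, and so
\begin{equation}\label{comm}
a^mu=uc^ma^m\qquad\text{for all }m\in\Z.
\end{equation}
In particular $a$ normalizes $U_a$. Define
\[B=\{a\in A:\ a^{m_k}x\to x\text{ whenever }m_k\to_S0\}.\]
This set contains $A_0$.

\smallskip
\noindent\emph{Step 1: $B$ is a normal subgroup of $G$.}
Let $a\in B$, let $m_k\to_S0$, and let $y_k\to y$ in $X$. We claim that $a^{m_k}y_k\to y$. Write $y=ubx$ with $u\in U_a$ and $b\in A$. For large $k$ we can write $y_k=u_kbx$, with $u_k\in U_a$ and $u_k\to u$. By (\ref{comm}) there are $c_k\in A_0$ with
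\[a^{m_k}y_k=u_kc_k^{m_k}b\,(a^{m_k}x),\]
and this tends to $ubx=y$. Taking $y_k=(a')^{m_k}x$ with $a'\in B$ shows that $B$ is closed under products. Taking $y_k=g^{-1}x$ shows that $gag^{-1}\in B$ for all $g\in G$. Closure under inverses is clear from the definition.

\smallskip
\noindent\emph{Step 2: every $a\in A$ has a positive power in $B$.}
Put $V=U_a$. The sets $a^iVx$ are $V$-orbits of equal positive measure. So some power $b=a^j$, with $j\ge1$, preserves $Vx$. Let $V'$ be an open normal subgroup of $V$, and choose an $S$-number $e$ such that $c^e\in V'$ for all $c\in A_0$. By (\ref{comm}), $b^e$ normalizes $V'$ and acts trivially on $V/V'$ by conjugation. Hence $b^e$ permutes the $V'$-orbits in $Vx$, commuting with the transitive action of $V/V'$ on them. The centralizer of a transitive permutation group acts freely, so the order of this permutation divides $|V/V'|$. Thus $b^mx\in V'x$ whenever $m$ is a multiple of the $S$-number $e\,|V/V'|$. The sets $V'x$ form a basis of neighbourhoods of $x$, so $b\in B$.

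\smallskip
\noindent\emph{Step 3: we may assume that $UB$ is transitive.}
By Steps 1 and 2, the sets $B_r=\{a\in A:a^{r!}\in B\}$ form an increasing sequence of normal subgroups of $G$ with union $A$. By Lemma \ref{normal}, some $UB_r$ is transitive. Enlarge $S$ so that it contains all primes at most $r$. Then $U$ is still pro-$S$, and the new group $B$ contains $B_r$.

\smallskip
\noindent\emph{Step 4: climbing.}
The group $U$ has finite orbits on $A/A_0$. So $B$ is the union of a chain $A_0=C_0\le C_1\le\cdots$ of subgroups normalized by $U$, with each $C_n/A_0$ finitely generated. Put $O_n=UC_n$. These open subgroups have union $UB$.

Fix $n$, and write $C=C_{n+1}$ and $O=O_{n+1}$. Let $V$ be the kernel of the action of $U$ on $C/A_0$. It is open and contains $A_0$, and it is normalized by $C$, by (\ref{comm}). Applying the definition of $B$ to finitely many generators of $C$ modulo $A_0$, we find an $S$-number $m$ such that the $m$-th power of each of them preserves $Vx$. Write $C^m$ for the group of $m$-th powers in $C$. Then
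\begin{equation}\label{powers}
C^mA_0\text{ preserves }Vx.
\end{equation}
Since $C^mA_0$ has finite index in $C$, the set $Cx$ lies in finitely many translates of $Vx$. So the orbit $Ox=UCx$ is compact.

Now put $C'=C_nC^m$ and $O'=UC'$. By (\ref{powers}) we have $O'x\subset UC_nVx=O_nx$, so $O'x=O_nx$. As $C\cap U=A_0\le C'$, we can identify $O/O'$ with the abelian $S$-group $C/C'$. Under this identification $C$ acts by translations and $U$ acts by automorphisms. Hence $O$, and therefore $O_x$, acts on $C/C'$ through a solvable $S$-group of affine transformations. By Lemma \ref{ratio} and Proposition \ref{gap}, the ratio
\[\mu(O_nx)/\mu(O_{n+1}x)=\mu(O'x)/\mu(Ox)\]
is either $1$ or at most $1-\delta$, where $\delta>0$ depends only on $S$.

By Lemma \ref{climb} and Step 3, $X=O_nx$ for large $n$. We have seen that these orbits are compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(\ref{ma})]
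Let $R$ be an open solvable normal subgroup of $G$.

Suppose first that $G$ is totally disconnected. We use induction on the derived length of $R$. If $R$ is trivial, then $G$ is discrete and $H$ has finite index. Otherwise, let $A$ be the closure of the last non-trivial term of the derived series of $R$, and let $G_1$ be the closure of $AH$. The subgroup $G_1/A$ has finite covolume in $G/A$, so it is cocompact by induction. Hence $G_1$ is compactly generated. It has the open solvable subgroup $R\cap G_1$, and it contains $H$ with finite covolume. By Proposition \ref{abelian}, $H$ is cocompact in $G_1$, and so in $G$.

In general, let $G^\circ\le R$ be the identity component of $G$, and let $G_1$ be the closure of $G^\circ H$. By the previous case applied to $G/G^\circ$, the subgroup $G_1$ is cocompact. Choose an open subgroup $O\le R$ with $O/G^\circ$ compact. Each double coset $OgH$ is closed and invariant under right multiplication by $G^\circ H$, so it equals $OgG_1$. Therefore $O$ has finitely many orbits in $X$.

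It remains to see that each orbit $Oy$ is compact. By the Gleason--Yamabe theorem \cite[Section 4.6]{MZ}, $O$ has a compact normal subgroup $W$ such that $O/W$ is a Lie group with finitely many components. This Lie group is solvable, and $O_yW/W$ is a closed subgroup of finite covolume in it. Mostow's theorem, applied to the identity component, shows that this subgroup is cocompact. So $Oy$ is compact.
\end{proof}

\section{An example and further comments}\label{ex}

\subsection{The construction}

We shall define $G$ by its action on a set $X$, and take for $\Gamma$ the stabilizer of a point.

Let $F=\Alt(5)$. For sets $J\subset I$, let $F_J\le F^I$ be the group of functions that are constant on $J$ and trivial outside $J$. We need a familiar commutator trick, used for instance in \cite{Bar}.

\begin{lemma}\label{ring}
Let $M$ be a subgroup of $F^I$. The family of sets $J\subset I$ with $F_J\le M$ is closed under intersections, differences and finite unions.
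\end{lemma}

\begin{proof}
Since $F$ is perfect, $[F_J,F_{J'}]=F_{J\cap J'}$. Differences and disjoint unions are obtained by multiplying functions.
\end{proof}

Let $K=F^{\Z}$, with the product topology, and let $E=K\rtimes\langle t\rangle$, where $(tkt^{-1})(i)=k(i-1)$. As an abstract group $K$ is locally finite, being a power of a finite group. For $n\ge0$ let $P_n=2^n+2^{n+1}\Z$. These sets are pairwise disjoint. Put $S_0=1$ and $\Lambda_0=\langle t\rangle$, and for $n\ge1$ put
\[S_n=F_{P_1}\times\cdots\times F_{P_n},\qquad\Lambda_n=S_n\times\langle t^{2^{n+1}}\rangle.\]
Let $W$ be the union of the $P_n$ with $n$ even, and let $\Phi=F_W\times F_{\Z\smallsetminus W}$. Let $D\le K$ be generated by the groups $t^j\Phi t^{-j}$, $j\in\Z$.

\begin{lemma}\label{toeplitz}
The group $D$ contains $t^jS_nt^{-j}$ for all $j$ and $n$.
\end{lemma}

\begin{proof}
The family $\mathcal R$ of sets $J$ with $F_J\le D$ is invariant under translation, and it contains $W$, $\Z\smallsetminus W$ and $\Z$. Suppose that $2^n\Z\in\mathcal R$. Let $W_n$ be whichever of $W$ and $\Z\smallsetminus W$ contains $P_n$. If $i\in2^{n+1}\Z$, then one of $i$ and $i+2^{n+1}$ lies in $P_{n+1}$, which is disjoint from $W_n$. Hence
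\[P_n=2^n\Z\cap W_n\cap(W_n-2^{n+1}).\]
By Lemma \ref{ring}, $\mathcal R$ contains $P_n$ and $2^{n+1}\Z=2^n\Z\smallsetminus P_n$. By induction it contains every $P_n$.
\end{proof}

Define the $E$-set
\[X=(K\times\{1,\dots,5\})\ \sqcup\ \bigsqcup_{n\ge1}E/\Lambda_n.\]
Each \emph{sheet} $K\times\{\ell\}$ is a copy of $E/\Lambda_0$, on which $K$ acts by left translation and $t$ acts by conjugation. We call the fifth sheet \emph{level} $0$, and we call $E/\Lambda_n$ \emph{level} $n$. Write $[k,j]_n$ for the point $kt^j\Lambda_n$ of level $n$. Thus $[k,j]_0=(k,5)$ for all $j$. For $n\ge1$, such a point amounts to a \emph{phase} $j$ modulo $2^{n+1}$ together with a coset $k\,t^jS_nt^{-j}$.

We introduce three types of permutations of $X$. Each fixes the points not mentioned in its definition.
\begin{itemize}
\item For $i\in\Z$ and $f\in F$, the involution $a_{i,f}$ exchanges
\[[k,i-2^n]_{n-1}\quad\text{and}\quad[k,i-2^n]_n\]
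for all $n\ge1$ and all $k\in K$ with $k(i)=f$. We call the exchanges with a given value of $n$ the \emph{$n$-th link}.
\item For $d\in D$, the permutation $b_d$ sends $(k,5)$ to $(kd^{-1},5)$.
\item For a clopen set $\Omega\subset K$ and $\sigma\in F$, the permutation $c_{\Omega,\sigma}$ sends $(k,\ell)$ to $(k,\sigma(\ell))$ for $k\in\Omega$.
\end{itemize}
We check that $a_{i,f}$ is well defined. Put $j=i-2^n$, so that $i\in P_n+j$. The elements of $t^jS_nt^{-j}$ that are trivial at $i$ are exactly those of $t^jS_{n-1}t^{-j}$. So the $n$-th link is a bijection between two subsets of levels $n-1$ and $n$. On level $n\ge1$, the $n$-th and $(n+1)$-st links involve the phases $i-2^n$ and $i$, which are distinct modulo $2^{n+1}$. So different links do not overlap.

Let $N\le\Sym(X)$ be generated by all these permutations, which we call the \emph{standard generators}. For $k\in K$ we have
\begin{align*}
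ka_{i,f}k^{-1}&=a_{i,k(i)f},& kb_dk^{-1}&=b_d,& kc_{\Omega,\sigma}k^{-1}&=c_{k\Omega,\sigma},\\
ta_{i,f}t^{-1}&=a_{i+1,f},& tb_dt^{-1}&=b_{tdt^{-1}},& tc_{\Omega,\sigma}t^{-1}&=c_{t\Omega t^{-1},\sigma}.
\end{align*}
So $E$ normalizes $N$, and each element of $N$ is centralized by an open subgroup of $K$. Giving $N$ the discrete topology, we obtain a totally disconnected locally compact group
\[G=N\rtimes E\]
in which $K$ is compact and open. It acts transitively on the set $X$. Put $x_\ell=(1,\ell)$ for $\ell=1,\dots,5$, and let $\Gamma$ be the stabilizer of $x_1$. Note that $t\in\Gamma$.

\subsection{Proof of part (\ref{mb})}

\begin{prop}\label{lf}
The group $N$ is locally finite.
\end{prop}

\begin{proof}
Let $\Sigma$ be a finite set of standard generators. A finitely generated group has only finitely many subgroups of each finite index. So it suffices to bound the sizes of the orbits of $\langle\Sigma\rangle$ in $X$. Choose $r$ such that $|i|\le r$ for all $a_{i,f}\in\Sigma$, and choose $n_0\ge1$ with $2^{n_0}>2r$. In this proof, links refer only to the elements of $\Sigma$.

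On a level $n\ge n_0$, the $n$-th link moves only points with phase within $r$ of $2^n$, and the $(n+1)$-st link moves only points with phase within $r$ of $0$. These two sets of phases are disjoint. So for $n>n_0$, a point moved by the $n$-th link is moved by no other link, and by no generator of type $b$ or $c$. Its phase also determines $i$. Its orbit therefore consists of one point of level $n$ and at most $|F|$ points of level $n-1$.

Every other non-trivial orbit lies in the union $X'$ of the sheets and the levels at most $n_0$, and involves only the first $n_0$ links. Let $D_0\le K$ be generated by the elements $d$ with $b_d\in\Sigma$ and by the finitely many groups $t^jS_{n_0}t^{-j}$. This group is finite. To a point $(k,\ell)$ or $[k,j]_n$ of $X'$ we associate the coset $kD_0$. This is well defined, and it is constant on each orbit under consideration. At most $|D_0|\,(5+2^{n_0+2})$ points of $X'$ give the same coset, which is the required bound.
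\end{proof}

It follows that $G$ is amenable. Also $N\rtimes K$ is locally finite as an abstract group, so $\Gamma$ is (locally finite)-by-cyclic.

The group $G$ is compactly generated. Indeed, it is generated by $K$, $t$, $a_{0,1}$, the $b_\phi$ with $\phi\in\Phi$, and the $c_{\Omega,\sigma}$ with $\Omega=\{k:k(0)=1\}$. To obtain the other generators of type $c$, regard them as functions $K\to F$, conjugate by $E$, and apply Lemma \ref{ring} with $I=K$.

\begin{prop}
The subgroup $\Gamma$ is a non-uniform lattice in $G$.
\end{prop}

\begin{proof}
The group $K$ acts freely on the sheets, so $\Gamma\cap K=1$ and $\Gamma$ is discrete. The modular function of $G$ is trivial on the torsion group $N\rtimes K$, and it is trivial on $t$ because $t$ normalizes $K$. So $G$ is unimodular, and $G/\Gamma$ has an invariant measure. Identify $G/\Gamma$ with $X$, and normalize Haar measure so that $K$ has volume $1$. Then the open orbit $Ky$ has measure $1/|K_y|$.

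Each sheet is a free $K$-orbit. Level $n\ge1$ consists of $2^{n+1}$ orbits, with stabilizers of order $60^n$. So the covolume of $\Gamma$ is
\[5+\sum_{n\ge1}\frac{2^{n+1}}{60^n}<\infty.\]
Since there are infinitely many open $K$-orbits, $G/\Gamma$ is not compact.
\end{proof}

The next proposition completes the proof of Theorem \ref{main}(\ref{mb}).

\begin{prop}
The group $\Gamma$ is finitely generated.
\end{prop}

\begin{proof}
Fix $\tau\in F$ with $\tau(1)=5$. Let $\Gamma'$ be generated by the following finitely many elements, all of which fix $x_1$:
\begin{enumerate}[(i)]
\item $t$, the $a_{0,f}$ with $f\in F$, and the $b_\phi$ with $\phi\in\Phi$;
\item the $c_{K,\sigma}$ with $\sigma(1)=1$;
\item the $c_{\Omega,\sigma}$ with $\sigma\in F$ and $\Omega=\{k:k(0)=f\}$, where $f\ne1$;
\item the elements $c_{K,\tau}^{-1}\,b_\phi\,c_{K,\tau}\cdot\phi$ with $\phi\in\Phi$.
\end{enumerate}
We show that $\Gamma'=\Gamma$.

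By (i), $\Gamma'$ contains all standard generators of types $a$ and $b$. Every clopen set not containing $1$ is obtained from the sets $\{k:k(i)=f\}$, $f\ne1$, by finitely many intersections, differences and unions. So by (iii) and Lemma \ref{ring}, $\Gamma'$ contains $c_{\Omega,\sigma}$ whenever $1\notin\Omega$. By (ii), it then also contains $c_{\Omega,\sigma}$ whenever $\sigma(1)=1$.

By Lemma \ref{toeplitz}, associating the coset $kD$ to a point $(k,\ell)$ or $[k,j]_n$ gives a well defined function on $X$, and this function is $N$-invariant. If $\nu kt^j\in\Gamma$ with $\nu\in N$, then $(k,1)$ lies in $Nx_1$, so $k\in D$. Thus the image of $\Gamma$ in $E$ lies in $D\rtimes\langle t\rangle$. By (i) and (iv), the image of $\Gamma'$ is all of $D\rtimes\langle t\rangle$. It therefore suffices to prove that $\Gamma\cap N\le\Gamma'$.

Let $g\in\Gamma\cap N$. Choose a finite symmetric set $\Sigma$ of standard generators, containing all the $c_{K,\sigma}$, such that $g$ lies in $N_0=\langle\Sigma\rangle$. By Proposition \ref{lf} the orbit $Y=N_0x_1$ is finite, and it contains $x_1,\dots,x_5$. Choose an open normal subgroup $V$ of $K$ with the following properties: $V$ centralizes $N_0$; every set $\Omega$ occurring in $\Sigma$ is a union of cosets of $V$; and $Vx_1\cap Y=\{x_1\}$.

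Since $V$ commutes with $N_0$, the orbits $Vy$, $y\in Y$, are free and pairwise disjoint. So we may regard $\Sym(Y)$ as a subgroup of $\Sym(X)$, where $\pi$ sends $vy$ to $v\pi(y)$ and fixes the complement of $VY$. A permutation of $X$ that commutes with $V$ and preserves $Y$ normalizes $\Alt(Y)$, and acts on it through its restriction to $Y$. Observe that $c_{V,\sigma}$ is the element of $\Alt(Y)$ that permutes $x_1,\dots,x_5$ according to $\sigma$.

For $s\in\Sigma$, put $s'=s$ if $s$ has type $a$ or $b$, and put $s'=c_{\Omega\smallsetminus V,\sigma}$ if $s=c_{\Omega,\sigma}$. In either case $s\in s'\Alt(Y)$, because $\Omega\cap V$ is $V$ or empty. The element $s'$ lies in $\Gamma'$, commutes with $V$, preserves $Y$ and fixes $x_1,\dots,x_4$. It agrees with $s$ on $Y\smallsetminus\{x_1,\dots,x_5\}$. Let $N'\le\Gamma'$ be generated by the elements $s'$. Then
\begin{equation}\label{factor}
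N_0\subset\Alt(Y)\,N'.
\end{equation}

We claim that $N'$ is transitive on $Y\smallsetminus\{x_1,\dots,x_4\}$. Take a path from $x_1$ to a point $y\in Y\smallsetminus\{x_1,\dots,x_5\}$ with steps in $\Sigma$, and consider its last visit to $\{x_1,\dots,x_5\}$. Generators of type $c$ preserve this set, and generators of types $a$ and $b$ fix $x_1,\dots,x_4$. So the path leaves from $x_5$, by a generator of type $a$ or $b$. From then on, each step $s$ can be replaced by $s'$. This proves the claim.

The $3$-cycles $(x_2\,x_3\,x_4)$ and $(x_2\,x_3\,x_5)$ have the form $c_{V,\sigma}$ with $\sigma(1)=1$, so they lie in $\Gamma'$. Conjugating the second one by $N'$, we find that $\Gamma'$ contains $(x_2\,x_3\,y)$ for every $y\in Y\smallsetminus\{x_1,x_2,x_3\}$. Hence $\Gamma'$ contains $\Alt(Y\smallsetminus\{x_1\})$.

Finally, write $g=\pi\nu$ as in (\ref{factor}), with $\pi\in\Alt(Y)$ and $\nu\in N'$. Both $g$ and $\nu$ fix $x_1$, so $\pi$ does too. Thus $\pi\in\Gamma'$, and $g\in\Gamma'$.
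\end{proof}

\subsection{Further comments}

The group $G$ also contains a uniform lattice, namely $N\rtimes\langle t\rangle$. Like the group of positive isometries of a Diestel--Leader graph, $G$ is an extension of $\Z$ by an increasing union of compact open subgroups. The proof of Corollary \ref{dl} shows that the successive indices in this union cannot be bounded. The last proof exhibits the source of the large indices: $N$ contains alternating groups of arbitrarily large degree.

One can think of $K$ as a row of lamps, and of $t$ as a step of the lamplighter. On level $n$, the lamps in each of the progressions $P_1,\dots,P_n$ are wired to a common switch, and configurations that differ by throwing these switches are identified. Passing to the next level wires up one more progression. This divides the mass of a $K$-orbit by $60$ and, from level $1$ on, only doubles the number of orbits, so the cusp has finite volume. The stabilizers grow along the cusp much as they do for non-uniform tree lattices \cite{BL}. Here, however, the lamplighter must walk further and further between one link and the next. This keeps $N$ locally finite, and so makes $G$ amenable.

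\end{document}
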